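\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem*{PFR}{PFR Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MV}{\mathbf{MV}}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\Ghat}{\widehat{G}}

\begin{document}
\title{Short Proofs of Upper Bounds for Matching Vector Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Matching Vector (MV) family in $\Z_m^n$ consists of vectors $u_1,\ldots,u_t$ and $v_1,\ldots,v_t$ such that $\ip{u_i}{v_j}=0$ exactly when $i=j$. Such families underlie the known constant query locally decodable codes of sub-exponential length. Bhowmick, Dvir and Lovett proved two upper bounds on $t$. If the inner products take at most $q$ values then $t\le q^{O(q\log q)}m^{n/2}$. If $m$ is fixed then $t\le 2^{O(n/\log n)}$, assuming the polynomial Freiman-Ruzsa (PFR) conjecture, which has since been proved.

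We give short proofs of both results. They also give better bounds, namely $64^q m^{n/2}$ and $2^{O(n^{1-c})}$ with $c=c(m)>0$. The first proof is elementary. The second uses the same two tools as the original one, PFR and the Balog-Szemer\'edi-Gowers theorem, but applies them to lower the rank of the family directly, without looking for monochromatic rectangles.
\end{abstract}

\section{Introduction}

Two lists $U=(u_1,\ldots,u_t)$ and $V=(v_1,\ldots,v_t)$ over $\Z_m^n$ form a \emph{Matching Vector family} (MV family) of size $t$ if $\ip{u_i}{v_j}=0 \pmod m$ holds for $i=j$ and for no other pair. The family is \emph{$q$-restricted} if these inner products take at most $q$ values. We write $\MV(m,n)$ for the maximum size of an MV family in $\Z_m^n$, and $\MV(m,n,q)$ for the maximum size of a $q$-restricted one.

For a fixed prime $m$ the quantity $\MV(m,n)$ is polynomial in $n$ (see \cite{DGY}), while Grolmusz \cite{Gro} constructed families of super-polynomial size already for $m=6$. Bhowmick, Dvir and Lovett \cite{BDL} proved the two upper bounds for general $m$ quoted in the abstract. Dvir and Hu \cite{DH} refined the method behind the first of them to obtain $\MV(m,n)\le 100m^{n/2+8.47}$. The second has recently been improved for $3$-restricted families, by Aggarwal and Obremski \cite{AO} and by Saraogi \cite{Sar}, who do not need PFR. For unrestricted families and general fixed $m$ we know of no earlier improvement of that bound, and of no other proof of it. Table~\ref{table} compares these results with ours.

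\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Setting & Upper bound & Reference\\ \hline
any $m$ & $100m^{n/2+8.47}$ & \cite{DH}\\ \hline
any $m$, $q$-restricted & $q^{O(q\log q)}m^{n/2}$ & \cite{BDL}\\ \hline
any $m$, $q$-restricted & $64^q m^{n/2}$ & Theorem~\ref{thm-1}\\ \hline
fixed $m$, $3$-restricted & $2^{O(\sqrt{n\log n})}$ & \cite{AO,Sar}\\ \hline
fixed $m$ & $2^{O(n/\log n)}$ & \cite{BDL}, using PFR\\ \hline
fixed $m$ & $2^{O(n^{1-c})}$ & Theorem~\ref{thm-2}, using PFR\\ \hline
\end{tabular}
\caption{Upper bounds on the size of MV families in $\Z_m^n$.}
\label{table}
\end{table}

\begin{THM}\label{thm-1}
Let $m\ge2$ and $n,q\ge1$. Then $\MV(m,n,q)\le 64^q\, m^{n/2}$.
\end{THM}

The second theorem of \cite{BDL} takes the following statement as its hypothesis. It was later proved by Gowers, Green, Manners and Tao \cite{GGMT}, with $c_m=O(m^3)$.\footnote{In \cite[Theorem 1.1]{GGMT} the assumption is on $|A+A|$, which is at most $K^2|A|$ by Pl\"unnecke's inequality. In \cite{BDL} the group is $\Z_m^n$. That case implies the general one: embed $G$ in some $\Z_m^n$ and intersect $H$ with $G$.}

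\begin{PFR}
For every $m\ge2$ there is a constant $c_m$ with the following property. Let $G$ be a finite abelian group with $mG=0$, let $K\ge2$, and let $A\subseteq G$ be a nonempty set with $|A-A|\le K|A|$. Then $A$ lies in the union of at most $K^{c_m}$ cosets of a subgroup $H$ with $|H|\le|A|$.
\end{PFR}

\begin{THM}\label{thm-2}
For every $m\ge2$ there are $c=c(m)>0$ and $d(m)$ such that, for all $n\ge1$,
\[ \MV(m,n)\le 2^{d(m)\,n^{1-c}}. \]
\end{THM}

Both constants are explicit in terms of $c_m$, and one can take $c=\Omega(m^{-3})$. Since $n^c\ge c\log n$, Theorem~\ref{thm-2} implies the bound $2^{O_m(n/\log n)}$ of \cite{BDL}.

\subsection{Lower Bounds on MV Codes}

A locally decodable code allows any one message symbol to be recovered from a few queries to a corrupted codeword. In the construction developed in \cite{Yek,Efr,DGY}, a $q$-restricted MV family of size $k$ in $\Z_m^n$ yields a $q$-query code with message length $k$ and block length $N=m^n$. Our theorems translate as follows.

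\begin{COR}
Every such code has $N\ge 2^{-12q}k^2$. If $m$ is fixed, it also has $N\ge\exp\left(\Omega_m\left((\log k)^{1+c}\right)\right)$, with $c=c(m)$ as in Theorem~\ref{thm-2}.
\end{COR}

For fixed $m$, the bound obtained in \cite{BDL} is $N\ge\exp(\Omega_m(\log k\log\log k))$.

\subsection{Proof Overview}

Let $\omega=e^{2\pi i/m}$ and consider the matrix $F_{ij}=\omega^{\ip{u_i}{v_j}}$. It is obtained by selecting rows and columns from the character table of an abelian group $G$, initially $\Z_m^n$. Both proofs repeatedly pass to a subfamily for which a smaller group will do.

Since $F$ equals $1$ only on its diagonal, some entrywise power $F^a$ is \emph{biased}, meaning that its average entry is not too small. Bias forces either the rows or the columns to have collision probability at least about $|G|^{-1/2}$, where $G$ is now a group that represents $F^a$. Theorem~\ref{thm-1} comes from keeping a largest set of colliding rows and repeating.

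For Theorem~\ref{thm-2} let $r=\log|G|$, and let $X,Y\,$ be a random row and a random column. Replacing $X$ and $Y$ by differences of two independent copies at worst raises the bias to the fourth power. We can afford $\frac14\log r$ rounds of this, so one of the two iterated differences, say that of $X$, still has collision entropy at most $0.6r$. In some round the entropy hardly grows, and PFR then gives a subgroup modulo which most of the entropy is gone. Repeating this in the quotient, we find a subgroup $H$ with $\log|H|\le 3r/4$ such that one coset of $H$ contains a $2^{-O(r^{1-c})}$ fraction of the rows. On the corresponding subfamily, $H$ essentially takes the place of $G$. Thus $r$ drops by a constant factor, and the losses form a geometric series.

The proof in \cite{BDL} instead uses PFR to find a monochromatic rectangle, which requires a backward induction through the iterated difference sets. It converts the rectangle into a drop in rank by a block triangular decomposition. It also needs two notions of rank, a reduction to collision free families, and an induction on the prime factors of $m$. None of these steps is needed here.

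Several of our ingredients come from earlier work. The use of a biased character together with collision probabilities, and the iteration that follows several ranks at once, are from \cite{BDL}. Our rank is their column rank, measured in bits. Taking iterated differences until they stop growing, and then applying PFR, is the idea of Ben-Sasson and Zewi \cite{BZ} and of Ben-Sasson, Lovett and Ron-Zewi \cite{BLR}. Green, Manners and Tao \cite{GMT} apply PFR in successive quotients, for Shannon entropy and for a different purpose. The polynomial in Lemma~\ref{lem-bias} is the decoding polynomial of MV codes \cite{Efr,DGY}.

\subsection{Organization}

Section~\ref{sec-prelim} contains the definitions and the facts shared by the two proofs. Theorem~\ref{thm-1} is proved in Section~\ref{sec-thm1}. Section~\ref{sec-thm2} deduces Theorem~\ref{thm-2} from a rank reduction lemma, which is proved in Section~\ref{sec-reduce}.

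\section{General preliminaries}\label{sec-prelim}

\paragraph{Notations:} Logarithms are to base $2$. The integer $m\ge2$ is fixed, and a \emph{group} always means a finite abelian group $G$ with $mG=0$. We write the dual group $\Ghat$ additively, and denote by $\chi(x,y)$ the value of the character $y\in\Ghat$ at $x\in G$. Recall that $\Ghat$ is isomorphic to $G$ and that its dual is $G$. For a $t\times t$ matrix $F$, we denote by $F^a$ the \emph{entrywise} $a$'th power, and by $F_W$ the submatrix with rows and columns in $W\subseteq[t]$. The \emph{bias} of $F$ is $\bias(F)=\left|\E_{i,j\in[t]}F_{ij}\right|$.

\subsection{MV Matrices: Basic Facts and Definitions}

\begin{define}[Rank]
A $t\times t$ complex matrix $F$ \emph{factors through} a group $G$ if there are $x_1,\ldots,x_t\in G$ and $y_1,\ldots,y_t\in\Ghat$ with $F_{ij}=\chi(x_i,y_j)$ for all $i,j$. We define $\rank(F)$ as the minimum of $\log|G|$ over all such groups.
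\end{define}

This is the only notion of rank we use, and all matrices below factor through some group. In particular their entries are $m$'th roots of unity. If $F$ factors through $G$ then so do $F_W$ and $F^a$, and the transpose of $F$ factors through $\Ghat$. So none of these operations increases the rank. The all ones matrix has rank $0$, and every other matrix has rank at least $1$.

\begin{define}[MV matrix]
A matrix $F$ that factors through a group is an \emph{MV matrix} if $F_{ij}=1$ exactly when $i=j$.
\end{define}

A $q$-restricted MV family in $\Z_m^n$ gives the MV matrix $F_{ij}=\omega^{\ip{u_i}{v_j}}$, which has at most $q$ distinct entries and rank at most $n\log m$. If $F$ is an MV matrix then so is every $F_W$.

\begin{claim}\label{clm-coset}
Let $F_{ij}=\chi(x_i,y_j)$ be a factorization through $G$. Suppose that the points $x_i$ with $i\in W$ lie in one coset of a subgroup $H$, and that the entries of $F_W$ are $e$'th roots of unity, where $e$ divides $m$. Then $\rank(F_W)\le\log|H|+\log e$.
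\end{claim}
\begin{proof}
Fix $k\in W$. For $i,j\in W$ we have $F_{ij}=\chi(x_i-x_k,y_j)F_{kj}$. Hence $F_W$ factors through $H\times\Z_e$, using the points $(x_i-x_k,1)$ and the characters $(z,u)\mapsto\chi(z,y_j)(F_{kj})^u$.
\end{proof}

\begin{lem}\label{lem-bias}
Let $F$ be an MV matrix with exactly $q$ distinct entries and of size $t\ge2^q$. Then there is $1\le a<q$ such that $\bias(F^a)\ge2^{-q}$. Moreover, $F^a$ is not the all ones matrix.
\end{lem}
\begin{proof}
Let $S$ be the set of the $q-1$ off-diagonal values, and write
\[ f(z)=\prod_{s\in S}(1-z/s)=1+\sum_{a=1}^{q-1}\gamma_a z^a. \]
Both $|f(1)|$ and $\sum_a|\gamma_a|$ are at most $2^{q-1}$. As $f$ vanishes on $S$, we have $|\E_{i,j}f(F_{ij})|=|f(1)|/t\le1/2$. Therefore $\sum_a|\gamma_a|\bias(F^a)\ge1/2$, and some $a$ has $\bias(F^a)\ge2^{-q}$. The last assertion holds because $z^a=1$ has fewer than $q$ solutions.
\end{proof}

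\subsection{Probability Distributions}

Let $X$ be a random element of a group $G$, and let $X'$ be an independent copy of it. The \emph{collision probability}, the \emph{collision entropy} and the \emph{difference} of $X$ are
\[ \cp(X)=\Pr[X=X'],\qquad h(X)=-\log\cp(X),\qquad DX=X-X'. \]
We write $D^\ell$ for $\ell$ applications of $D$. Note that $D$ commutes with reduction modulo a subgroup, and that the most likely value of $X$ has probability at least $\cp(X)$. The distribution of $DX$ is an average of translates of that of $X$, so convexity gives
\begin{equation}\label{eq-mono}
0\le h(X)\le h(DX).
\end{equation}

For independent $X\in G$ and $Y\in\Ghat$ let $\bias(X,Y)=|\E\,\chi(X,Y)|$. Given a factorization $F_{ij}=\chi(x_i,y_j)$, a \emph{random row} is $X=x_i$ and a \emph{random column} is $Y=y_j$, for independent uniform indices $i,j$. In this case $\bias(X,Y)=\bias(F)$. The next lemma is standard; its first part goes back to \cite{CG}.

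\begin{lem}\label{lem-cs}
For independent $X\in G$ and $Y\in\Ghat$,
\[ \textup{(a)}\ \ \bias(X,Y)^2\le|G|\cp(X)\cp(Y),\qquad\quad \textup{(b)}\ \ \bias(X,Y)^4\le\bias(DX,DY). \]
\end{lem}
\begin{proof}
By Cauchy-Schwarz, $\bias(X,Y)^2\le\cp(X)\sum_{x\in G}|\E\,\chi(x,Y)|^2$, and the last sum equals $|G|\cp(Y)$ by orthogonality of characters. This proves (a). For (b), Cauchy-Schwarz gives $\bias(X,Y)^2\le\E_Y|\E_X\chi(X,Y)|^2=\bias(DX,Y)$. Now do the same in the second variable.
\end{proof}

\section{Proof of Theorem~\ref{thm-1}}\label{sec-thm1}

For an MV matrix $F$ of size $t$ let $\rho(F)=t\cdot2^{-\rank(F)/2}$. We have to show that $\rho(F)\le64^q$ when $F$ has at most $q$ distinct entries. We do so by iterating the following lemma.

\begin{lem}\label{lem-step}
Let $F$ be an MV matrix with exactly $q$ distinct entries and of size $t\ge2^q$. Then there are $1\le a<q$ and $W\subseteq[t]$ such that $(F_W)^a$ is all ones and $\rho(F_W)\ge4^{-q}\rho(F)$.
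\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Let $F_0$ be the MV matrix of a $q$-restricted family. Given $F_k$, let $q_k$ be the number of its distinct entries, and let $e_k\ge q_k$ be the order of the cyclic group that they generate. If $F_k$ has size less than $2^{q_k}$ we stop. Otherwise we let $F_{k+1}$ be the submatrix given by Lemma~\ref{lem-step}.

The order $e_{k+1}$ divides $e_k$, and $e_{k+1}\le a<q_k\le e_k$. Thus $e_1<q$ and $e_{k+1}\le e_k/2$. So the process stops at some $F_z$, and $q_0+\cdots+q_z\le q+(e_1+\cdots+e_z)\le3q$. Since $\rho(F_z)<2^{q_z}$, we get $\rho(F_0)\le4^{q_0+\cdots+q_z}\le64^q$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem-step}}

Factor $F$ through a group $G$ with $\log|G|=\rank(F)$, and let $X,Y$ be a random row and column. Take $a$ from Lemma~\ref{lem-bias}. We apply Lemma~\ref{lem-cs}(a) in the group $aG$, to $aX$ and the restriction of $Y$ to $aG$. Two characters $y,y'$ have the same restriction if and only if $ay=ay'$, so
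\[ 4^{-q}\le\bias(F^a)^2\le|aG|\cp(aX)\cp(aY). \]
Since $|a\Ghat|=|aG|$, we may transpose if necessary and assume that $\cp(aX)\ge2^{-q}|aG|^{-1/2}$. Then $ax_i$ is constant on a set $W$ of size at least $2^{-q}|aG|^{-1/2}t$.

For $i,j\in W$ we have $(F_{ij})^a=\chi(ax_i,y_j)=\chi(ax_j,y_j)=1$. Also, the points $x_i$ with $i\in W$ lie in one coset of $\{x:ax=0\}$, a subgroup of size $|G|/|aG|$. Claim~\ref{clm-coset} with $e=\gcd(a,m)<q$ gives $2^{\rank(F_W)}\le q|G|/|aG|$. Hence $\rho(F_W)\ge2^{-q}q^{-1/2}\rho(F)\ge4^{-q}\rho(F)$. \qed

\section{Proof of Theorem~\ref{thm-2}}\label{sec-thm2}

The main step is the following lemma, which we prove in Section~\ref{sec-reduce}.

\begin{lem}[Rank Reduction Lemma]\label{lem-reduce}
There are constants $0<c\le1/2$ and $r_0$, depending only on $m$, for which the following holds. Let $M$ be a $t\times t$ matrix with ones on the diagonal, with $\rank(M)=r\ge1$ and $\bias(M)\ge2^{-m}$. Then there is $W\subseteq[t]$ with
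\[ |W|\ge2^{-r_0r^{1-c}}\,t\qquad\text{and}\qquad\rank(M_W)\le4r/5. \]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Let $F$ be the MV matrix of a family of size $t$ in $\Z_m^n$, and start with $W=[t]$. Suppose that $|W|\ge2^m$. As $F_W$ has at most $m$ distinct entries, Lemma~\ref{lem-bias} gives $1\le a<m$ such that $M=(F_W)^a$ has bias at least $2^{-m}$ and rank at least $1$. Replace $W$ by the subset given by Lemma~\ref{lem-reduce}, and call this a step of type $a$. Repeat as long as $|W|\ge2^m$.

For each $a$, the rank of $(F_W)^a$ starts at no more than $n\log m$ and never increases. Before a step of type $a$ it is at least $1$, and that step multiplies it by at most $4/5$. So there are finitely many steps of type $a$, and together they decrease $\log|W|$ by at most
\[ r_0\sum_{j\ge0}\left((4/5)^j\,n\log m\right)^{1-c}\le10r_0(n\log m)^{1-c}. \]
At the end $|W|<2^m$. Summing over $a$ gives $\log t\le m+10mr_0(n\log m)^{1-c}$.
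\end{proof}

\section{Small subgroups from biased matrices}\label{sec-reduce}

It remains to prove Lemma~\ref{lem-reduce}. For $A\subseteq G$ let $E(A)$ be the number of solutions in $A$ of $x_1-x_2=x_3-x_4$. We use the Balog-Szemer\'edi-Gowers theorem in the following form.

\begin{thm}[{\cite{BS,Gow}; see \cite[Section 2.5]{TV}}]\label{thm-bsg}
There is an absolute constant $c_0\ge 1$ such that, if $K\ge2$ and $E(A)\ge|A|^3/K$, then some $A'\subseteq A$ has $|A'|\ge K^{-c_0}|A|$ and $|A'-A'|\le K^{c_0}|A'|$.
\end{thm}

Apply PFR to $A'$ and let $B=c_0(1+c_m)$. We obtain:
\begin{itemize}
\item[($*$)] If $A\neq\emptyset$, $K\ge2$ and $E(A)\ge|A|^3/K$, then there is a subgroup $H$ with $|H|\le|A|$, one of whose cosets contains at least $K^{-B}|A|$ elements of $A$.
\end{itemize}
We first transfer ($*$) from sets to random variables, by the usual device of discarding very light and very heavy points. Let $C=8(16B+6)$.

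\begin{lem}\label{lem-pfr}
Let $X$ be a random element of $G$ with $h(DX)\le h(X)+\lambda$, where $\lambda\ge1$. Then there is a subgroup $H$ with $\log|H|\le h(X)+C\lambda$ and $h(X\bmod H)\le C\lambda$.
\end{lem}
\begin{proof}
For $f:G\to\R$ let $\hat f(y)=\sum_xf(x)\chi(x,y)$, and define $\|f\|\ge0$ by
\[ \|f\|^4=\sum_{x_1-x_2=x_3-x_4}f(x_1)f(x_2)f(x_3)f(x_4)=\frac1{|G|}\sum_{y\in\Ghat}|\hat f(y)|^4. \]
The last expression shows that $\|\cdot\|$ is a norm. By Parseval's identity it also shows that $\|f\|^4\le\|f\|_1^2\|f\|_2^2$, where $\|f\|_1=\sum_x|f(x)|$ and $\|f\|_2^2=\sum_xf(x)^2$.

Let $\mu$ be the distribution of $X$, let $p=\cp(X)=\|\mu\|_2^2$, and let $K=81\cdot2^\lambda$. The hypothesis says that $\|\mu\|^4=\cp(DX)\ge81p/K$. Put
\[ A=\{x:\ p/K\le\mu(x)\le pK\}, \]
and write $\mu=\mu_-+\mu1_A+\mu_+$, where $\mu_-$ and $\mu_+$ are the parts of $\mu$ below and above this range. Then $\|\mu_-\|_2^2\le p/K$ and $\|\mu_+\|_1\le\|\mu\|_2^2/(pK)=1/K$. So $\|\mu_-\|^4$ and $\|\mu_+\|^4$ are both at most $p/K$, and the triangle inequality gives $\|\mu1_A\|^4\ge p/K$. Since $\mu\le pK$ on $A$, it follows that
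\[ |A|^3\ge E(A)\ge K^{-5}p^{-3}. \]
In particular $|A|\ge K^{-2}/p$. Since $\mu\ge p/K$ on $A$, we also have $|A|\le K/p$, and therefore $E(A)\ge|A|^3/K^8$.

Now ($*$) gives a subgroup $H$ with $|H|\le K/p$, one of whose cosets has probability at least $K^{-8B}|A|\cdot p/K\ge K^{-8B-3}$. Thus $h(X\bmod H)\le(16B+6)\log K$. The lemma follows as $\log K\le8\lambda$.
\end{proof}

Let $L=\lceil10C\rceil$. The next lemma says that every $L$ rounds of differencing can be traded for a factor of $10$ in entropy.

\begin{lem}\label{lem-iterate}
Let $s\ge0$ be an integer and let $b\ge10^sL$. If $X$ is a random element of $G$ with $h(D^{sL}X)\le b$, then there is a subgroup $H$ with $\log|H|\le5b/4$ and $h(X\bmod H)\le b/10^s$.
\end{lem}
\begin{proof}
We use induction on $s$. For $s=0$ take $H=\{0\}$. Let $s\ge1$. By \eqref{eq-mono}, the numbers $h(D^jX)$ with $(s-1)L\le j\le sL$ form a nondecreasing sequence in $[0,b]$. So some $(s-1)L\le j<sL$ has $h(D^{j+1}X)\le h(D^jX)+b/L$. Lemma~\ref{lem-pfr}, applied to $D^jX$ with $\lambda=b/L$, gives a subgroup $H_0$ with
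\[ \log|H_0|\le b+b/10\qquad\text{and}\qquad h(D^jX\bmod H_0)\le b/10. \]
By \eqref{eq-mono} in $G/H_0$, we have $h(D^{(s-1)L}(X\bmod H_0))\le b/10$. The inductive hypothesis in $G/H_0$, with $b/10$ in place of $b$, now gives a subgroup $H\supseteq H_0$ with $\log|H/H_0|\le b/8$ and $h(X\bmod H)\le b/10^s$. Finally, $\log|H|\le b+b/10+b/8\le5b/4$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-reduce}:}
Set $c=1/(4L)$ and $r_0=100(m+L)^2$. Factor $M$ through a group $G$ with $\log|G|=r$, and let $X,Y$ be a random row and column.

\emph{Case 1: $r\le r_0$.} There is a set $W$ of size at least $2^{-r}t\ge2^{-r_0r^{1-c}}t$ on which $x_i$ is constant. For $i,j\in W$ we have $M_{ij}=M_{jj}=1$, so $\rank(M_W)=0$.

\emph{Case 2: $r>r_0$.} Let $s=\lfloor c\log r\rfloor$ and $\ell=sL$, so that $4^\ell\le\sqrt r$. Applying Lemma~\ref{lem-cs}(b) $\ell$ times gives $\bias(D^\ell X,D^\ell Y)\ge2^{-m\sqrt r}$. By Lemma~\ref{lem-cs}(a),
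\[ h(D^\ell X)+h(D^\ell Y)\le r+2m\sqrt r\le6r/5. \]
Transposing if necessary, we may assume that $h(D^\ell X)\le3r/5$. As $10^sL\le4^\ell L\le L\sqrt r\le3r/5$, Lemma~\ref{lem-iterate} applies with $b=3r/5$. It gives a subgroup $H$ with
\[ \log|H|\le3r/4\qquad\text{and}\qquad h(X\bmod H)\le r/2^s\le2r^{1-c}. \]
Let $W$ be the set of indices $i$ for which $x_i$ lies in the most likely coset of $H$. Then $|W|\ge2^{-2r^{1-c}}t$, and Claim~\ref{clm-coset} with $e=m$ gives $\rank(M_W)\le3r/4+\log m\le4r/5$. \qed

\begin{thebibliography}{GGMT24}

\bibitem[AO26]{AO}
D.~Aggarwal and M.~Obremski.
Subexponential upper bounds for 3-restricted matching vector families.
ECCC Report TR26-141, 2026.

\bibitem[BDL12]{BDL}
A.~Bhowmick, Z.~Dvir, and S.~Lovett.
New bounds for matching vector families.
arXiv:1204.1367, 2012. Also in \emph{Proc.\ 45th STOC}, pages 823--832, 2013.

\bibitem[BLR14]{BLR}
E.~Ben-Sasson, S.~Lovett, and N.~Ron-Zewi.
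An additive combinatorics approach relating rank to communication complexity.
\emph{J.\ ACM}, 61(4), 2014.

\bibitem[BS94]{BS}
A.~Balog and E.~Szemer\'edi.
A statistical theorem of set addition.
\emph{Combinatorica}, 14(3):263--268, 1994.

\bibitem[BZ11]{BZ}
E.~Ben-Sasson and N.~Zewi.
From affine to two-source extractors via approximate duality.
In \emph{Proc.\ 43rd STOC}, 2011.

\bibitem[CG88]{CG}
B.~Chor and O.~Goldreich.
Unbiased bits from sources of weak randomness and probabilistic communication complexity.
\emph{SIAM J.\ Comput.}, 17(2):230--261, 1988.

\bibitem[DGY11]{DGY}
Z.~Dvir, P.~Gopalan, and S.~Yekhanin.
Matching vector codes.
\emph{SIAM J.\ Comput.}, 40(4):1154--1178, 2011.

\bibitem[DH13]{DH}
Z.~Dvir and G.~Hu.
Matching-vector families and LDCs over large modulo.
arXiv:1304.4819, 2013.

\bibitem[Efr09]{Efr}
K.~Efremenko.
3-query locally decodable codes of subexponential length.
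In \emph{Proc.\ 41st STOC}, 2009.

\bibitem[GGMT24]{GGMT}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
Marton's conjecture in abelian groups with bounded torsion.
arXiv:2404.02244, 2024.

\bibitem[GMT23]{GMT}
B.~Green, F.~Manners, and T.~Tao.
Sumsets and entropy revisited.
arXiv:2306.13403, 2023.

\bibitem[Gow98]{Gow}
W.~T. Gowers.
A new proof of Szemer\'edi's theorem for arithmetic progressions of length four.
\emph{Geom.\ Funct.\ Anal.}, 8(3):529--551, 1998.

\bibitem[Gro00]{Gro}
V.~Grolmusz.
Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs.
\emph{Combinatorica}, 20(1):71--86, 2000.

\bibitem[Sar26]{Sar}
S.~Saraogi.
Improved subexponential upper bounds for 3-restricted matching vector families.
arXiv:2608.27859, 2026.

\bibitem[TV06]{TV}
T.~Tao and V.~Vu.
\emph{Additive Combinatorics}.
Cambridge University Press, 2006.

\bibitem[Yek08]{Yek}
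S.~Yekhanin.
Towards 3-query locally decodable codes of subexponential length.
\emph{J.\ ACM}, 55(1), 2008.

\end{thebibliography}

\end{document}
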